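\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\pf}{\noindent\textit{Proof. }}
\newcommand{\eop}{$_{\Box}$\medskip}

\begin{document}

\title{All Spaces with Quotient Singularities Have Resolutions\\
with Discrepancies Bounded by the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
From dimension four on, a Gorenstein quotient singularity need not have a crepant resolution, and one may ask how far from crepant its resolutions have to be. We prove that every $n$-dimensional complex space with quotient singularities has a resolution whose discrepancies are bounded in terms of $n$ alone. The resolution is an isomorphism over the smooth locus, the local groups are arbitrary, and no toroidal structure is assumed. The corresponding statement fails for terminal threefold singularities. The proof combines the geometry of numbers with toric modifications of orbifolds.
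\end{abstract}

\section{Introduction}

\noindent Let $G$ be a finite subgroup of $\mathrm{SL}(n,\CC)$. For $n\le 3$ the quotient $\CC^n/G$ has a crepant resolution (see \cite{Roan}), and the McKay correspondence describes its exceptional divisors in terms of $G$ (Ito and Reid \cite{IR}). For $n\ge4$ there are terminal quotient singularities \cite{MS}, and every resolution of such a singularity has a divisor of positive discrepancy. The divisors which \cite{IR} attaches to the elements of $G$ have discrepancy less than $n$, but extracting them does not in general give a smooth space. The usual resolution algorithms then run through a number of rounds which grows with $|G|$, and the discrepancies grow from round to round. What remains of crepancy in higher dimensions is therefore the following problem.

\begin{question}\label{Q}
Do $n$-dimensional quotient singularities have resolutions whose discrepancies are bounded independently of the groups?
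\end{question}

\noindent For toric resolutions of toric singularities, this is the problem of triangulating a simplicial cone into unimodular cones with \textit{short} generators. It was studied by Bruns and Gubeladze \cite{BG}, by von Thaden and Bruns \cite{vTB}, and by von Thaden \cite{vT}, whose bound is polynomial in $|G|$. Bounds depending only on $n$ were obtained in \cite{BG,Cov} for unimodular \textit{covers}, which do not define resolutions. For the related dilation theorem of Knudsen, Mumford and Waterman \cite{KKMS}, Kantor and Sarkaria \cite{KS} found a uniform factor for polytopes of dimension three (see also \cite{SZ}). The bounds of \cite{HPPS,Liu} in higher dimensions depend on the volume.

There is a second difficulty. A space with quotient singularities carries no torus action and no distinguished coordinates. Toric resolutions of its charts need not glue, nor leave the smooth locus alone. The algorithms of W{\l}odarczyk \cite{W1}, Bergh \cite{Be} and Bergh--Rydh \cite{BR} deal with this, but they give no uniform bound on discrepancies. We answer Question~\ref{Q} in its global form.

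\begin{theorem}\label{Main}
For every $n$ there is a constant $c_n$ with the following property. Every $n$-dimensional complex space $X$ with quotient singularities has a resolution $f:Y\to X$ such that $f^{-1}(\Sing X)$ is a simple normal crossing divisor and all discrepancies of $f$ are at most $c_n$.
\end{theorem}

\noindent The hypothesis on the singularities cannot be replaced by ``terminal'', let alone by ``log terminal''.

\begin{theorem}\label{Term}
Let $m\ge1$. Every resolution of the terminal threefold $\{x^2+y^2+z^2=w^{2m+1}\}\subset\CC^4$ has an exceptional divisor of discrepancy at least $m$.
\end{theorem}

\noindent The idea behind Theorem~\ref{Main} is to regard a large abelian stabilizer as an approximation of a torus, and to lower the \textit{dimension} of that torus in one round. The number of rounds then depends only on $n$. In \S\,2 we fix notation and make the stabilizers abelian. In \S\,3 we dissect a Cayley simplex into blocks, generalizing the treatment of empty tetrahedra in \cite{KS,SZ}, and in \S\,4 we use these blocks to triangulate an orthant. Section 5 introduces the invariant on which the induction runs and describes its maximal locus. In \S\,6 we glue the local modifications and finish the proof. Theorem~\ref{Term} is proved in \S\,7.\medskip

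\noindent Throughout, complex spaces are normal. A \textit{resolution} of $X$ is a proper bimeromorphic map $f:Y\to X$ from a complex manifold which is an isomorphism over $X\smallsetminus\Sing X$. It is \textit{not} required to be projective. Its \textit{discrepancies} are the coefficients of the exceptional prime divisors in $K_Y-f^*K_X$.

\section{Orbifold models and their charts}

\noindent\textsf{(a)} For a nonempty set $A$ in a real vector space, $\dir(A)$ is the linear span of $A-A$. The \textit{width} of a linear form $\varphi$ on $A$ is $\sup\varphi(A-A)$. We need Khinchine's flatness theorem (see \cite{KL}).

\begin{theorem}[Flatness]\label{Flat}
There is a constant $\omega_n$ with the following property. Let $\Lambda$ be a lattice of rank between $1$ and $n$, and let $K\subset\Lambda_\RR$ be a full-dimensional bounded convex set with no point of $\Lambda$ in its interior. Then some nonzero $\varphi\in\Lambda^*$ has width at most $\omega_n$ on $K$.
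\end{theorem}

\noindent\textsf{(b)} All orbifolds are effective. Such an orbifold is determined by its underlying complex space and its ramification indices along divisors. A space $X$ with quotient singularities underlies a unique orbifold $\mathcal X$ whose stabilizers contain no pseudoreflections. These stabilizers are nontrivial exactly over $\Sing X$.

Finite diagonal groups $G\subset(\CC^*)^n$ correspond to lattices $N\supset\ZZ^n$, with $G\cong N/\ZZ^n$. A \textit{marked fan} is a simplicial fan with a nonzero vector of $N$, its \textit{generator}, chosen on each ray. Generators need not be primitive. A marked fan with support $\RR^n_{\ge0}$ defines a toric orbifold which is proper and birational over $\CC^n/G$. A maximal cone with generators $v_1,\dots,v_n$ gives a chart with group $N/\sum\ZZ v_i$. In this chart, a linear form $\psi$ which is integral on $N$ is the invariant Laurent monomial with exponents $\psi(v_1),\dots,\psi(v_n)$.\medskip

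\noindent\textsf{(c)} A \textit{model} of $X$ is an orbifold $\mathcal Y$, proper and bimeromorphic over $X$, together with a locally finite family of smooth divisors $D_i$ with normal crossings. We require that the \textit{boundary} $D=\bigcup D_i$ lies over $\Sing X$, and that $\mathcal Y\smallsetminus D$ is identified with an open part of $\mathcal X$.

At a point $x\in\mathcal Y$, let $I$ index the $D_i$ through $x$. A \textit{chart} at $x$ has coordinates $y_i$ ($i\in I$) and $z_j$ on which the stabilizer $G_x$ acts linearly. We choose them so that $D_i=\{y_i=0\}$, each $y_i$ is semi-invariant, and the span of the $z_j$ is invariant. A local generator of a Cartier multiple $mK_X$ pulls back to a unit times
\[
\Big(\prod_{i\in I}y_i^{a_i-1}\,dy\wedge dz\Big)^{\otimes m},
\]
where $a_i>0$. The \textit{height} of the model is the supremum of $1$ and all the $a_i$.

The model is \textit{divisorial} if $G_x$ acts faithfully on the $y_i$ for every $x$. Then $G_x\subset(\CC^*)^I$, and we also take the $z_j$ to be semi-invariant. We write vectors of the corresponding lattice $N_x$ as $(u,w)$, with $u\in\RR^I$. Divisoriality means that $w$ is integral whenever $(0,w)\in N_x$. In a toric modification of the chart, the divisor with generator $(u,w)$ has the number
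\begin{equation}\label{height}
a=\sum_i a_iu_i+\sum_j w_j .
\end{equation}

\noindent The next lemma is the divisorialification of Bergh and Rydh \cite{BR}. We include the argument in order to record the height.

\begin{lemma}\label{Div}
$X$ has a divisorial model of height at most $n$.
\end{lemma}

\pf Start with $\mathcal X$ and the empty boundary. In any model, let $K_x\subset G_x$ be the subgroup acting trivially on the $y_i$, and let $\delta(x)$ be the codimension of $\Fix(K_x)$. For $x'$ near $x$ we have $K_{x'}=K_x\cap G_{x'}$. Hence $\delta(x')\le\delta(x)$, with equality exactly on $\Fix(K_x)$. So the locus where $\delta$ is maximal is a closed smooth suborbifold, cut out locally by linear equations in the $z_j$.

If the maximum is positive, blow up this locus and add the exceptional divisor to the boundary. The new divisor lies over $\Sing X$ and has $a=\delta(x)\le n$. A point $\tilde x$ over a point $x$ of the center is given by a normal line $\ell$. The group $K_{\tilde x}$ lies in $K_x$ and acts trivially on $\ell$. Its representation on the tangent space at $\tilde x$ is therefore isomorphic to the one at $x$, where it fixes $\Fix(K_x)\oplus\ell$. Thus $\delta(\tilde x)<\delta(x)$. After at most $n$ blow-ups we have $\delta=0$ everywhere. \eop

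\noindent\textsf{(d)} We shall use canonical desingularization in the following form \cite{BM,W2}. To a complex space $V$ and a nowhere dense closed analytic subset $B\supset\Sing V$ one can assign a proper bimeromorphic map from a manifold. This map is an isomorphism over $V\smallsetminus B$, the preimage of $B$ is a simple normal crossing divisor, and the assignment commutes with local analytic isomorphisms of pairs.

\section{Twisted dissections of Cayley simplices}

\noindent\textsf{(a)} Let $C$ be a simplex of dimension at most $n$ whose vertices are partitioned among faces $S_0,\dots,S_r$ of positive dimension, $r\ge0$. Put
\[
L=\dir(S_0)\oplus\dots\oplus\dir(S_r),\qquad \varepsilon=\frac1{2r+2}.
\]
Split the vertices of each $S_j$ into two nonempty sets, spanning faces $S_j^+$ and $S_j^-$. For a sign vector $s\in\{+,-\}^{r+1}$ we set $s_{r+1}:=-s_0$ and
\[
R_s:=\varepsilon\sum_{j=0}^r\big(S_j+S_j^{s_j}\big),\qquad
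E_j(s):=\begin{cases}S_j&\text{if } s_j=s_{j+1},\\ S_j^{s_j}&\text{if } s_j\ne s_{j+1}.\end{cases}
\]
Then $R_s\subset C$ and $\dir(R_s)=L$. The twist $s_{r+1}=-s_0$ forces at least one sign change. Hence
\begin{equation}\label{proper}
\dir(E(s))\ne L,\qquad\text{where } E(s):=E_0(s)+\dots+E_r(s).
\end{equation}
For $0\le l\le r$ we define
\[
P_{s,l}:=\conv\Big(R_s\cup\bigcup_{j\ne l}E_j(s)\Big),\qquad \Omega_s:=P_{s,0}\cup\dots\cup P_{s,r}.
\]

\begin{lemma}[Dissection Lemma]\label{Diss}\ \\
\emph{(i)} For fixed $s$, the polytopes $P_{s,l}$ have the dimension of $C$ and meet in common faces.\\
\emph{(ii)} The sets $\Omega_s$ cover $C$.\\
\emph{(iii)} Let $x\in\relint R_s$, $x'\in\Omega_s$ and $0<t\le1$. Then $tx+(1-t)x'$ lies in $\relint C$, and it lies in no $\Omega_{s'}$ with $s'\ne s$.
\end{lemma}

\pf For a point of $C$, let $b_j^\pm$ be the sum of its barycentric coordinates at the vertices of $S_j^\pm$. Put $h_j=b_j^++b_j^-$ and $\mu=\min_jh_j$. On $R_s$ all the $h_j$ are equal. So the point lies in $P_{s,l}$ if and only if $h_l=\mu$ and, for each $j$, its $S_j$-component belongs to
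\[
\tfrac\mu2S_j+\tfrac\mu2S_j^{s_j}+(h_j-\mu)E_j(s).
\]
The last condition reads
\begin{equation}\label{ineq}
b_j^{s_j}\ge\mu/2\quad\text{if }s_j=s_{j+1},\qquad\qquad b_j^{-s_j}\le\mu/2\quad\text{if }s_j\ne s_{j+1}.
\end{equation}
Thus the inequalities (\ref{ineq}) describe $\Omega_s$.

(i) The polytope $P_{s,l}$ contains $R_s$, and modulo $L$ it is an $r$-simplex. So it has full dimension. The intersection $P_{s,l}\cap P_{s,l'}$ is the face $\{h_l=h_{l'}\}$ of each of the two polytopes.

(ii) Call a point \textit{general} if no $b_j^\pm$ equals $\mu/2$. General points are dense. Since $h_j\ge\mu$, at most one of $b_j^+,b_j^-$ is smaller than $\mu/2$. Put $\eta_j=\pm$ if $b_j^\mp<\mu/2$, and $\eta_j=0$ if neither is. For a general point, (\ref{ineq}) says that
\[
s_j=\eta_j\ \text{ if }\eta_j\ne0,\qquad\qquad s_j=s_{j+1}\ \text{ if }\eta_j=0 .
\]
If $h_l=\mu$, then $\eta_l\neq0$. Starting at $l$ and going backwards cyclically, we find exactly one solution $s$. So each general point lies in exactly one $\Omega_s$. The sets $\Omega_s$ are closed, and (ii) follows.

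(iii) At $x$ all barycentric coordinates are positive and all inequalities (\ref{ineq}) are strict. The function $\mu$ is affine on a polytope $P_{s,l}$ containing $x'$, so both statements also hold at $tx+(1-t)x'$. A neighbourhood of this point therefore lies in $\Omega_s$. If the point belonged to $\Omega_{s'}$, then by (i) this neighbourhood would contain general points of $\Omega_{s'}$. Hence $s'=s$. \eop

\noindent\textsf{(b)} The polytope $\varepsilon E(s)$ is a Minkowski summand of $R_s$, because $E_j(s)$ is one of $S_j$ and $S_j^{s_j}$. Write $R_s=\varepsilon E(s)+R'_s$, fix a Euclidean norm, and define a bounded convex function on $R_s$ by
\[
g_s(x):=\min\big\{\,\|y\|^2\ \big|\ y\in R'_s,\ x-y\in\varepsilon E(s)\,\big\}.
\]

\begin{lemma}[Thinness Lemma]\label{Thin}
Let $\Lambda$ be a lattice spanning $L$, and let $A$ be a translate of $\Lambda$ in the affine hull of $R_s$. Fix $l$. Let $\lambda$ be an affine function on $C$ such that $\lambda\le g_s$ on $A\cap\relint R_s$ and $\lambda\le0$ on $E_j(s)$ for $j\ne l$. Assume that the sets
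\[
K:=\{x\in R_s\mid g_s(x)\le\lambda(x)\},\qquad T_j:=\{x\in E_j(s)\mid\lambda(x)=0\}\quad(j\ne l)
\]
are nonempty and that their direction spaces span $L$. Then some nonzero $\varphi\in\Lambda^*$ has width at most $\omega_n/\varepsilon$ on $K$ and on every $T_j$.
\end{lemma}

\pf For each $j$, let $E_j^\lambda$ be the face of $E_j(s)$ on which $\lambda$ is maximal. Then $T_j=E_j^\lambda$ for $j\ne l$. In minimizing $g_s-\lambda$ over $R_s$, we may treat the two Minkowski summands separately. Since $\|y\|^2$ is strictly convex, the set of minimizers has the form
\[
K_0=y_0+\varepsilon\big(E_0^\lambda+\dots+E_r^\lambda\big).
\]
As $K$ is nonempty, $K_0\subset K$. If the minimum were $0$, we would have $K=K_0$. All the direction spaces would then lie in $\dir(E(s))$, contrary to (\ref{proper}).

So the minimum is negative. By convexity, $K$ has the dimension of $R_s$, and $g_s<\lambda$ on $\relint K$. Hence $\relint K$ contains no point of $A$. Theorem~\ref{Flat} gives a form $\varphi$ of width at most $\omega_n$ on $K$. Since $K$ contains a translate of $\varepsilon T_j$, the lemma follows. \eop

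\section{Thin triangulations of an orthant}

\noindent Fix an integer $W\ge1$. In \S\S\,4--6, \textit{bounded} means bounded in terms of $n$ and $W$ only. Let $J$ and $F$ be disjoint finite sets with $|J|+|F|\le n$. The set $F$ may be empty. We assume that the following are given.\smallskip

\noindent$\bullet$ A subspace $L\subset\RR^J$ of dimension $q\ge1$, contained in no coordinate hyperplane, and cut out by integral linear forms whose coefficients have absolute value at most $W$.\smallskip

\noindent$\bullet$ A lattice $N\supset\ZZ^J\times\ZZ^F$ whose projection $\overline N$ to $\RR^J$ is contained in $L+\ZZ^J$.\smallskip

\noindent There are boundedly many possibilities for $L$, but the index of $\ZZ^J\times\ZZ^F$ in $N$ is arbitrary.

\begin{proposition}\label{Orth}
There are marked fans $\Sigma_1,\dots,\Sigma_m$, pure of full dimension, the union of whose supports is $\RR^J_{\ge0}\times\RR^F_{\ge0}$, with the following properties.\smallskip\\
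\emph{(i)} All generators are bounded. Each is either one of the unit vectors $e_j$, $j\in F$, or is labelled \emph{plain} or \emph{raised}. A plain generator lies in $\ZZ^J\times\{0\}$. A raised generator $(u,w)$ has $u\in\RR^J_{>0}$ and $w\in(0,1]^F$.\smallskip\\
\emph{(ii)} If a cone of $\Sigma_a$ has a raised generator, then its relative interior does not meet the support of $\Sigma_b$ for any $b\ne a$.\smallskip\\
\emph{(iii)} Let $\tau$ be a maximal cone which contains all $e_j$, $j\in F$. Then there is a linear form $\psi$ on $\RR^J$, integral on $\overline N$ and nonzero on $L$, whose values on the projections of the generators of $\tau$ are bounded.
\end{proposition}

\pf Let $\Delta\subset\RR^J$ be the convex hull of $0$ and the unit vectors. Put $d=|J|$, and let $\pi:\RR^J\to\RR^J/L$ be the projection. We cover $\Delta\times\RR^F_{\ge0}$ by triangulated blocks and then take tangent cones at $0$.\medskip

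\noindent$\bullet$ \textit{First step: Cayley simplices.} We begin with the flattening construction of \cite[\S\,4]{AK}. Choose a rational triangulation of $\pi(\Delta)$ in which the image of every face of $\Delta$ is a union of simplices. The polytopes $\Delta\cap\pi^{-1}(\beta)$, for $\beta$ in this triangulation, subdivide $\Delta$.

Their vertices are mapped to vertices. Indeed, suppose that $x\in\relint\Phi$ for a face $\Phi$ of $\Delta$, and that $\pi(x)\in\relint\beta$. Then $\beta\subset\pi(\Phi)$. If $\dim\beta>0$, it follows that $x$ is interior to a segment in $\Phi\cap\pi^{-1}(\beta)$.

Refine this subdivision to a triangulation $\mathcal T$ without new vertices. The vertices of a maximal simplex $\sigma\in\mathcal T$ lie in $d-q+1$ fibres of $\pi$, over affinely independent points. The direction spaces of the faces of $\sigma$ in these fibres have direct sum $L$, by a dimension count. Those of the faces which have positive dimension span a simplex $C$ as in \S\,3. We call $C$ the \textit{core} of $\sigma$. It is the smallest face of $\sigma$ whose direction space contains $L$. Consequently every maximal simplex containing $C$ has core $C$.

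Apply \S\,3 to each core. All these choices depend only on $L$. So there is a bounded common denominator $c$ for the vertices of $\mathcal T$ and of all the polytopes $R_s$. Put $\Gamma:=\frac1c\overline N$.\medskip

\noindent$\bullet$ \textit{Second step: the blocks.} For a core $C$ and a sign vector $s$, the \textit{block} $\mathcal B(C,s)$ is the polyhedral complex with maximal cells
\begin{equation}\label{cell}
\conv(P_{s,l}\cup\kappa)\times\RR^F_{\ge0}.
\end{equation}
Here $0\le l\le r$, and $\kappa$ runs through the faces opposite to $C$ in the maximal simplices containing $C$. (If $C$ is itself maximal, $\kappa$ is empty.) By Lemma~\ref{Diss} the blocks cover $\Delta\times\RR^F_{\ge0}$.

Call the vertices of a block \textit{plain}. For each $p\in\Gamma\cap\relint R_s$ choose $w\in(0,1]^F$ with $(cp,w)\in N$, and call $(p,w/c)$ a \textit{raised} point. No coordinate is constant on $R_s$, by our assumption on $L$. Hence all coordinates of $p$ are positive.

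Give the vertices $p$ of $R_s$ and the raised points $(p,w/c)$ the weight $g_s(p)$, and give all other plain vertices the weight $0$. Regard the directions $e_j$, $j\in F$, as vertices at infinity of weight $0$. These weights induce regular subdivisions of the cells (\ref{cell}), which agree on common faces. Pulling the vertices in a fixed order refines them to a triangulation of the block.

Suppose that the block contains $0$. Then $0$ is a vertex, and the tangent cones at $0$ of the simplices containing it form a fan. We mark this fan by the vectors $e_j$ and by $c$ times the finite vertices adjacent to $0$. The fans obtained in this way are the $\Sigma_a$. Their supports cover the orthant, and (i) holds.\medskip

\noindent$\bullet$ \textit{Third step: proof of} (ii). Consider a point in the relative interior of a simplex of $\mathcal B(C,s)$ which has a raised vertex. Its projection to $\Delta$ is $tx+(1-t)y$, where $t>0$, $y\in\kappa$, and $x$ is a point of the kind considered in Lemma~\ref{Diss}\,(iii). In particular $x\in\relint C$. So every maximal simplex of $\mathcal T$ containing the projection has core $C$. Moreover, $x$ is determined by the projection, and $x$ lies in no $\Omega_{s'}$ with $s'\ne s$. Hence the point lies in no other block. Passing to tangent cones at $0$ gives (ii).\medskip

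\noindent$\bullet$ \textit{Fourth step: proof of} (iii). The cone $\tau$ comes from a maximal simplex, inside a cell (\ref{cell}), which contains all the directions $e_j$. The affine function $\lambda$ supporting this simplex in the regular subdivision has slope $0$ along each $e_j$. So $\lambda$ is a function on $\RR^J$.

The finite vertices of the simplex project to the vertices $0,p_1,\dots,p_d\in\Gamma$ of a $d$-simplex in $\Delta$. These lie in $d-q+1$ fibres of $\pi$, namely those containing $R_s$, the $E_j(s)$ with $j\ne l$, and the vertices of $\kappa$. The fibres lie over affinely independent points. Hence each of them is met, and the differences of vertices in a common fibre span $L$.

The vertices in the fibre of $R_s$ belong to the set $K$ of Lemma~\ref{Thin}, and those in the fibre of $E_j(s)$ belong to $T_j$. Each remaining fibre contains a single vertex. Apply the lemma with $\Lambda=\Gamma\cap L$, taking for $A$ the points of $\Gamma$ in the affine hull of $R_s$. We get a nonzero $\varphi\in\Lambda^*$ which is bounded on all differences of vertices in a common fibre.

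Now pick one vertex in each fibre, say $o_0=0,o_1,\dots,o_{d-q}$. Extend $\varphi$ to $\RR^J$ by setting $\varphi(o_i)=0$. Then all the $\varphi(p_i)$ are bounded. The index $\nu$ of $\Lambda+\sum\ZZ o_i$ in $\Gamma$ equals the index of $\sum\ZZ\pi(o_i)$ in $\pi(\Gamma)=\frac1c\pi(\ZZ^J)$. It is bounded because $o_i\in\Delta$. The form $\nu\varphi$ is integral on $\Gamma$. So $\psi:=\nu\varphi/c$ is integral on $\overline N$, and $\psi(cp_i)=\nu\varphi(p_i)$ is bounded. \eop

\section{From stabilizers to critical suborbifolds}

\noindent Let $\mathcal Y$ be a divisorial model, and let $(y,z)$ be a chart at $x\in\mathcal Y$.

\begin{definition}
\emph{A coordinate $z_j$ is \textit{active} if its character on $G_x$ has order greater than $W$, and \textit{passive} otherwise. Let $k_W(x)$ be the number of active coordinates. Let $L_W(x)\subset\RR^I$ be the common kernel of all $\psi\in\ZZ^I$ such that $\|\psi\|_\infty\le W$ and the monomial $y^\psi$ is $G_x$-invariant. Put $q_W(x)=\dim L_W(x)$. The pair $(k_W(x),q_W(x))$ is the \textit{$W$-type} of $x$.}
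\end{definition}

\noindent Types do not depend on the chart, and we order them lexicographically. (An induction on the number of non-divisorial coordinates also occurs in \cite{Be}.) Neither entry increases when $W$ increases.

A point $x'$ near $x$ has as its stabilizer the subgroup of $G_x$ which acts trivially on the coordinates not vanishing at $x'$. Therefore every coordinate which is active at $x'$ vanishes at $x'$ and is active at $x$. Also
\begin{equation}\label{semi}
L_W(x')\subset L_W(x)\cap\RR^{I'},\qquad\text{where } I'=\{i\in I\mid y_i(x')=0\}.
\end{equation}

Let $T_x\subset(\CC^*)^I$ be the subtorus corresponding to $L_W(x)$. Choose $|I|-q_W(x)$ independent forms $\psi$ as in the definition. The common kernel of their characters contains $G_x$ and has identity component $T_x$. Its number of components divides every maximal minor of the chosen forms. Hence
\begin{equation}\label{index}
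[G_x:G_x\cap T_x]\le n!\,W^n .
\end{equation}

For the rest of this section, assume that all $W$-types are at most $(k,q)$, where $q\ge1$. Let $x$ have type $(k,q)$. Let $J\subset I$ be the smallest set with $L_W(x)\subset\RR^J$, and let $F$ index the active coordinates. In the chart, put
\[
Z_x:=\{y_i=0\ (i\in J),\ z_j=0\ (j\in F)\}.
\]
Let $x^0$ be a general point of $Z_x$, and let $H_x:=G_{x^0}\cap T_x$. This is the subgroup of $G_x\cap T_x$ which acts trivially on the passive coordinates. So (\ref{index}) gives
\begin{equation}\label{B}
[G_x:G_{x^0}]\le[G_x:H_x]\le B:=n!\,W^{2n}.
\end{equation}
We call $x$ \textit{critical} if $x^0$ also has type $(k,q)$ and $H_x$ acts nontrivially on every $z_j$ with $j\in F$.

\begin{lemma}\label{Crit}
\emph{(i)} Every non-critical point has $BW$-type less than $(k,q)$.\\
\emph{(ii)} The critical points form a closed smooth suborbifold $Z\subset D$, which coincides with $Z_x$ near each $x\in Z$.\\
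\emph{(iii)} The following data are locally constant on $Z$: the set $J$ of boundary divisors, the subspace $L_W(x)\subset\RR^J$, the group $H_x\subset(\CC^*)^J$, and the multiset of characters of $H_x$ on the active coordinates.
\end{lemma}

\pf (i) We may assume that $x$ has $W$-type $(k,q)$. If $H_x$ acts trivially on an active coordinate, or if $k_W(x^0)<k$, then by (\ref{B}) some active coordinate has a character of order at most $BW$ on $G_x$. So $k_{BW}(x)<k$.

Otherwise $q_W(x^0)<q$. The forms defining $L_W(x^0)$ and the coordinate forms indexed by $I\smallsetminus J$ give $G_{x^0}$-invariant monomials. Multiplied by $[G_x:G_{x^0}]$, they give $G_x$-invariant ones. So $q_{BW}(x)\le q_W(x^0)<q$.

(ii) and (iii). Let $x$ be any point, and let $x'$ be a nearby point of type $(k,q)$. By (\ref{semi}), the sentence preceding it, and the maximality of $(k,q)$, the point $x$ also has type $(k,q)$. Moreover, $x$ and $x'$ have the same active coordinates and the same subspace $L_W$. Hence $x'\in Z_x$, the sets $Z_x$ and $Z_{x'}$ agree near $x'$, and $H_x=H_{x'}$. In particular, $x$ is critical if and only if $x'$ is. This shows that $Z$ is closed, that $Z\subset Z_x$ near $x$, and that (iii) holds.

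Conversely, let $x$ be critical and $x'\in Z_x$. Each entry of the type of $x'$ lies between the corresponding entries for $x^0$ and $x$. So $x'$ has type $(k,q)$, and it is critical by the above. \eop

\section{Final step: Gluing the local modifications}

\begin{proposition}[Reduction Step]\label{Red}
Let $\mathcal Y$ be a divisorial model of height at most $h$, all of whose $W$-types are at most $(k,q)$, with $q\ge1$. Then there is a divisorial model of height at most $c'h$ all of whose $W'$-types are less than $(k,q)$, where $c'$ and $W'$ depend only on $n$ and $W$.
\end{proposition}

\pf $\bullet$ \textit{First step: a common refinement.} For each connected component of $Z$, fix a numbering by $F$ of the characters in Lemma~\ref{Crit}\,(iii). We only use charts which respect this numbering. The action of $H=H_x$ on the coordinates indexed by $J\cup F$ defines a lattice $N$. Since $H\subset T_x$, this lattice and $L=L_W(x)$ satisfy the assumptions of \S\,4. For this component we fix fans $\Sigma_a$ as in Proposition~\ref{Orth}.

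The plain generators are bounded integral vectors. Hence there is a bounded number $C_0$ such that any simplicial cone spanned by plain generators and unit vectors is defined by integral equations and inequalities with coefficients of absolute value at most $C_0$. For $|I|\le n$, cut $\RR^I_{\ge0}$ by \textit{all} hyperplanes with such coefficients. Subdivide the resulting fan barycentrically, using the sum of the primitive ray vectors of each cone. Mark the rays by primitive vectors of $\ZZ^I$, and call the result $\Theta_I$. Its generators are bounded, and its restriction to a face $\RR^{I'}_{\ge0}$ is $\Theta_{I'}$.\medskip

\noindent$\bullet$ \textit{Second step: the local fans.} We attach to each $x\in\mathcal Y$ a marked fan $\Sigma_x$ with support $\RR^n_{\ge0}$. We refer to the unit vectors belonging to the $z_j$ as \textit{$z$-generators}. If $x\notin Z$, then $\Sigma_x$ is the join of $\Theta_I$ with the cone of the $z$-generators. We call this the \textit{standard fan}.

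Let $x\in Z$. Join each $\Sigma_a$ with the unit vectors indexed by $I\smallsetminus J$, which we declare plain, and with the passive $z$-generators. Every cone of such a join is a sum $\tau_0+\tau_1$, where $\tau_0$ is spanned by its plain generators and $\tau_1$ by the others. The cone $\tau_0$ is a union of cones $\theta\in\Theta_I$. Replace $\tau_0+\tau_1$ by all the cones $\theta+\tau_1$. This subdivides each of the joins, and we let $\Sigma_x$ be the set of all cones obtained, for all $a$.

Consider a point of one of the joins whose smallest cone has no raised generator. After the subdivision, its smallest cone is the same as in the standard fan. By Proposition~\ref{Orth}\,(ii), this applies to all points lying in two different joins. So the cones of $\Sigma_x$ have pairwise disjoint relative interiors. Since $\Sigma_x$ is closed under taking faces, it is a fan.

The same observation shows that $\Sigma_x$ is standard on every face of the orthant on which a coordinate from $J\cup F$ vanishes. Together with Lemma~\ref{Crit}, this gives the following compatibility. For any $x$ and any $x'$ near $x$, the toric modification defined by $\Sigma_x$ restricts near $x'$ to the one defined by $\Sigma_{x'}$ in the induced chart.\medskip

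\noindent$\bullet$ \textit{Third step: independence of the chart.} This is where the condition $w\in(0,1]^F$ is used. It makes the raised valuations stable in the sense of \cite{W1}, and the argument rests on the root vector fields of Demazure \cite{De}. For $x\notin Z$, put $H=\{1\}$.

Let $U$ be the smooth germ on which $G_x$ acts. A chart determines the normal toric modification $\widetilde U\to U$ with fan $\Sigma_x$. Our modification of $U/G_x$ has underlying space $\widetilde U/G_x$, and its orbifold structure is read off from the marking. It is therefore enough to show that $\widetilde U$, together with the divisors belonging to the generators other than the $z$-generators, does not depend on the chart.

Two charts differ by an automorphism $\phi$ of $U$ which commutes with $H$ and preserves each hyperplane $y_i=0$. The path $p\mapsto\phi(tp)/t$ joins $\phi$ to its linear part through such automorphisms. The linear ones form the group of units of a finite-dimensional $\CC$-algebra, which is connected. So $\phi$ is obtained by integrating time-dependent holomorphic vector fields $\xi$ which are $H$-invariant and tangent to the hyperplanes $y_i=0$.

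We claim that $\xi$ is regular along the divisor of each generator $v=(u,w)$ which is not a $z$-generator, and tangent to it. Write each term of $\xi$ as a Laurent monomial times $y_i\,\partial/\partial y_i$ or $z_j\,\partial/\partial z_j$. It suffices to show that the exponent of this monomial is nonnegative on $v$. The exponent is either a nonnegative vector or has the form $\mathbf m-e_j$ with $\mathbf m\ge0$, coming from a term in $\partial/\partial z_j$. So there is nothing to prove unless $v$ is raised and $j\in F$.

In that case, $H$-invariance gives $\langle\mathbf m,v\rangle\equiv w_j \pmod\ZZ$. The group $H$ acts nontrivially on $z_j$ and trivially on the coordinates outside $J\cup F$. So $\mathbf m$ has a nonzero entry in $J\cup F$, and $\langle\mathbf m,v\rangle>0$. Since $w_j\le1$, we conclude that $\langle\mathbf m,v\rangle\ge w_j$. This proves the claim.

Thus $\xi$ is regular in codimension one on the normal space $\widetilde U$, and hence everywhere. As $\widetilde U\to U$ is proper, the flow lifts. So $\phi$ lifts to an automorphism of $\widetilde U$ which preserves each of the divisors in question.

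The local modifications therefore glue to an orbifold $\mathcal Y'$, proper over $\mathcal Y$ and isomorphic to it outside $D$. We take as its boundary the divisors of all generators other than the $z$-generators. Each of them has a label which is independent of the chart: either an integral combination of the $D_i$, or a component of $Z$ together with a raised generator. Different generators of one cone have different labels. So the boundary consists of smooth divisors with normal crossings, and $\mathcal Y'$ is a model.\medskip

\noindent$\bullet$ \textit{Fourth step: the new model.} All generators are bounded, so (\ref{height}) gives the bound on the height. Every point of a toric chart can be moved arbitrarily close to its origin by the torus. It therefore suffices to check the remaining assertions at the origin of the chart of each maximal cone $\tau\in\Sigma_x$.

Suppose that a vector of $N_x$ has integral coefficients at the boundary generators of $\tau$. Subtracting these multiples leaves a vector $(0,w)\in N_x$, which is integral. Hence $\mathcal Y'$ is divisorial.

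Let $x\notin Z$. The characters of the $z$-coordinates keep their orders. The exponents of an invariant monomial $y^\psi$ in the new chart are at most a bounded multiple of $\|\psi\|_\infty$. By Lemma~\ref{Crit}\,(i), the $W'$-type is less than $(k,q)$ for a bounded $W'$.

Let $x\in Z$. The characters of the passive coordinates again keep their orders. If $\tau$ omits some $e_j$ with $j\in F$, then fewer than $k$ coordinates are active. Otherwise $\tau$ contains all the $z$-generators, and it lies in the join of a maximal cone to which Proposition~\ref{Orth}\,(iii) applies. Consider the following linear forms on $\RR^I$:
\begin{itemize}
\item the forms cutting out $L$ in $\RR^J$;
\item the form $\psi$ given by Proposition~\ref{Orth}\,(iii);
\item the coordinate forms indexed by $I\smallsetminus J$.
\end{itemize}
Their common kernel has dimension $q-1$. They are bounded on the generators of $\tau$, because the generators coming from $\Theta_I$ are bounded combinations of the plain generators of the join. After multiplication by $[G_x:H]\le B$ they are integral on $N_x$. They then give invariant monomials with bounded exponents in the new boundary coordinates. So the $W'$-type is at most $(k,q-1)$ for a bounded $W'$. \eop

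\noindent\textit{Proof of Theorem \ref{Main}.} Start with the model of Lemma~\ref{Div} and with $W=1$. All types are at most $(n,n)$. Suppose that all $W$-types are at most $(k,q)$. If $q\ge1$, apply Proposition~\ref{Red}. If $q=0$ and $k\ge1$, then by (\ref{index}) the points of type $(k,0)$ have stabilizers of order at most $n!\,W^n$. After replacing $W$ by this number, all types are at most $(k-1,n)$.

After at most $(n+1)^2$ steps all types equal $(0,0)$. We then have a divisorial model $\mathcal Y$ whose height $h$ and whose stabilizer orders are bounded in terms of $n$. Let $V$ be its underlying space. The boundary is exactly the preimage of $\Sing X$, since the stabilizers outside it are trivial. Let $Y\to V$ be the canonical desingularization of $V$ and its boundary, as in \S\,2\,\textsf{(d)}. Then $f:Y\to X$ is a resolution, and $f^{-1}(\Sing X)$ is a simple normal crossing divisor.

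Locally, $V$ with its boundary is isomorphic to one of finitely many germs $(\CC^n/G,\{\prod y_i=0\}/G)$, from a list depending only on $n$. Only finitely many prime divisors $E$ lie over the boundary in the canonical desingularizations of these germs. For each of them choose a divisor $E'$ over $\CC^n$ lying above it, with ramification index $e\ge1$. Let $A(E')$ be the log discrepancy of $E'$ over $\CC^n$. Comparing orders of pluricanonical forms, we see that the discrepancy $a(E)$ over $X$ satisfies
\[
e\,(a(E)+1)=A(E')+\sum_i(a_i-1)\operatorname{ord}_{E'}(y_i)\le A(E')+(h-1)\sum_i\operatorname{ord}_{E'}(y_i).
\]
The right-hand side is bounded in terms of $n$. \eop

\section{On terminal hypersurface singularities}

\noindent\textit{Proof of Theorem \ref{Term}.} Let $X$ be the given threefold and $f:Y\to X$ a resolution. We use the first coefficient of the motivic zeta function \cite{DL} of $w$. For $a\ge0$, let $Y_a$ be the set of points $p\in f^{-1}(0)$ such that $dw(p)\ne0$ and the unique component of $\{w=0\}$ through $p$ has coefficient $a$ in $K_Y-f^*K_X$. Put
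\[
\mathbf I(Y):=\sum_{a\ge0}P(Y_a)\,t^{-2a}\ \in\ \ZZ[t,t^{-1}],
\]
where $P$ is the virtual Poincar\'e polynomial. This is well defined: after a fixed smooth compactification of $X$ at infinity, $Y$ becomes a compact Moishezon manifold, and hence an algebraic space \cite{Ar}.

We claim that $\mathbf I(Y)$ does not depend on $Y$. By weak factorization \cite[Thm.~0.3.1]{AKMW}, any two resolutions are connected through resolutions of $X$ by blow-ups and blow-downs with smooth centers lying over $0$. Blow up such a center, of codimension $b$. Over a point with $dw=0$ we still have $dw=0$. Over a point of $Y_a$ in the center, the points with $dw\ne0$ form an affine space $\CC^{b-1}$, and the exceptional divisor has coefficient $a+b-1$. Since $P(\CC^{b-1})=t^{2(b-1)}$, the claim follows.

Now resolve $X$ by blowing up the singular point $m$ times. After $j$ blow-ups, the $w$-chart is $\{x^2+y^2+z^2=w^{2m+1-2j}\}$ and the other charts are smooth. In the $w$-chart the new exceptional divisor $E_j$ is the quadric cone $\{w=0\}$, and it has discrepancy $j$. The points of $E_j$ outside this chart lie on a second component of $\{w=0\}$. So $Y_j$ is the affine quadric cone without its vertex for $1\le j\le m$, and all other $Y_a$ are empty. Hence
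\[
\mathbf I(Y)=(t^4-1)\sum_{j=1}^mt^{-2j}.
\]
This has a pole of order $2m$ at $t=0$. Therefore every resolution has $Y_a\ne\varnothing$ for some $a\ge m$. \eop

\section{Comments and open problems}

\noindent(i) The proof does not give a projective resolution. Each block of \S\,4 is subdivided by a convex function, but these functions are not required to fit together. If $X$ is a complete algebraic variety, then $Y$ is a smooth proper algebraic space by \cite{Ar}.\medskip

\noindent(ii) We have not tried to estimate $c_n$, and the value given by the proof is very large. The singularity $\CC^n/\{\pm1\}$ shows that $c_n\ge n/2-1$. Can $c_n$ be taken polynomial in $n$, or even linear, as is the case for unimodular covers \cite{Cov}?\medskip

\noindent(iii) Sections 3 and 4 do not involve the ground field. Does Theorem~\ref{Main} hold for tame quotient singularities in positive characteristic? This would require replacements for the flows in \S\,6 and for the final use of canonical desingularization.\medskip

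\noindent(iv) In view of Theorem~\ref{Term}, it would be interesting to know which other classes of log terminal singularities have resolutions with bounded discrepancies. Quotients of smooth varieties by reductive groups are a natural first case.

\end{document}
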